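\documentclass[11pt,oneside]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\bT{\mathbb{T}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\def\cG{\mathcal{G}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\eps{\epsilon}
\def\curl{\operatorname{curl}}

\title{Blow-up with asymptotically unidirectional vorticity\\ in the 3D Euler flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Weak conditions on the oscillation of the vorticity direction are known to improve the bounds on 3D Navier-Stokes (NS) flows, and confinement of the direction to a cone excludes singularities. We show that this protection is lost without viscosity. We construct a smooth, finite-energy, axisymmetric solution of the unforced Euler equations on $\bR^3$ that blows up in finite time, although its velocity is bounded and the direction of its intense vorticity converges to \emph{one fixed vector}. Up to the blow-up time, the direction has a modulus of continuity smaller than \emph{every negative power of the logarithm}. This answers a question of Lei, Ren and Tian in the negative. It also shows that logarithmic conditions on the direction cannot bound the maximum of the vorticity in NS flows uniformly in the viscosity.
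\end{abstract}

\section{Introduction}

An unforced incompressible flow in $\bR^3$, with velocity $u$ and pressure $p$, obeys
\[
u_t+(u\cdot\nabla)u=\nu\triangle u-\nabla p,\qquad \operatorname{div}u=0 .
\]
These are the NS equations if $\nu>0$ and the Euler equations if $\nu=0$. The vorticity $\omega=\curl u$ satisfies
\[
\omega_t+(u\cdot\nabla)\omega=\nu\triangle\omega+(\omega\cdot\nabla)u .
\]
In a planar flow the direction $\xi=\omega/|\omega|$ is constant up to sign, and the stretching term $(\omega\cdot\nabla)u$ vanishes. The principle of \emph{geometric depletion} is that a flow in which $\xi$ is nearly constant should be nearly as well behaved.

\medskip

For $\nu>0$ the principle is well supported. Constantin and Fefferman \cite{CF} proved regularity when $\xi$ is Lipschitz in the region of intense vorticity. Beir\~ao da Veiga and Berselli \cite{BB} reduced this to $\frac12$-H\"older continuity, and Giga and Miura \cite{GM} to uniform continuity under a Type I bound. Bradshaw and Gruji\'c \cite{BG} obtained an $L\log L$ bound on $\omega$ when the mean oscillation of $\xi$ decays logarithmically. Do, Farhat, Gruji\'c and Xu \cite{DFGX}, whose paper is our starting point, showed that for algebraic blow-up profiles an iterated logarithm still gives a gain over $L^1$; see also \cite{Gr}. Lei, Ren and Tian \cite{LRT} proved regularity whenever the intense vorticity lies in a double cone.

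\medskip

All these proofs use the viscosity, so they leave open how much of the effect belongs to the nonlinearity itself. For $\nu=0$, the criteria of Constantin, Fefferman and Majda \cite{CFM} and of Deng, Hou and Yu \cite{DHY} involve derivatives of $\xi$, together with bounds on the velocity. Lei, Ren and Tian ask whether results like theirs hold for the Euler equations.

\medskip

We prove that they do not. Theorem~\ref{th:main} gives an Euler blow-up from smooth data, with bounded velocity, in which $\xi\to e_3$ uniformly as $|\omega|\to\infty$, and in which
\[
|\xi(x,t)-\xi(x',t)|\le C_N\bigl|\log|x-x'|\bigr|^{-N}\qquad\text{for every }N
\]
in the region of intense vorticity. This is much stronger than the conditions on $\xi$ in \cite{BG,DFGX,GM,LRT}. We do not reach a H\"older modulus, and we do not construct a singularity for $\nu>0$.

\medskip

Euler singularities were found by Elgindi \cite{El} for $C^{1,\alpha}$ data and by Chen and Hou \cite{CH} in the presence of a wall. Cascades of increasingly thin layers were developed for forced equations by C\'ordoba and Mart\'inez-Zoroa \cite{CM}, and then in the Boussinesq and axisymmetric settings in \cite{CLM,AB}. Unforced blow-up on $\bR^3$ from smooth data is due to OpenAI \cite{OA}; see the exposition of Zheng \cite{Zh}, and \cite{ABC} for the torus. The construction in \cite{OA,Zh} is the closest to ours. From it we take the induction through exact solutions, the amplification and subsequent turning of each wave, the use of an auxiliary phase variable and Gevrey bounds, the wave profiles with almost nonnegative derivative, and the use of coercive boundary value problems in time. The link between coercivity and an upper bound on the pressure Hessian goes back to Brenier \cite{Br}. No theorem from these works is used below.

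\medskip

The new point is a cascade that keeps the direction under control. Consider a centrifugally unstable layer with $\omega\approx Ge_3$, tilted by a small angle $\phi$. We let a wave grow in it exponentially, but only until its vorticity is about $\phi^{1/2}G$. The shear caused by the tilt then stretches this vorticity by the factor $1/\phi$, along $e_3$. The magnitude has now been multiplied by $\phi^{-1/2}$, and the direction has never moved by more than $C\phi^{1/2}$. The new layer carries a shear of its own, which would suppress the next instability, and we cancel it by a shooting argument. To obtain exact solutions we use one application of the contraction principle per layer, in place of a high-order expansion.

\medskip

Section 2 collects the lemmas needed to add one layer. Section 3 states and proves the main result. The Appendix treats a model Riccati equation.

\section{Results on Two-Point Problems and Wave Packets}

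The constants $C,c>0$, and those implicit in $O(\cdot)$ and $\asymp$, are absolute. We write $r$ for the distance to the third axis, $\varphi$ for the azimuth, $e_r=\nabla r$, and $v\otimes v'=vv'^T$. A map is \emph{poloidal} if it commutes with all orthogonal maps fixing $e_3$. Let $\cC$ be the circle $\{r=1,\ a_3=0\}$, and let $a_*=e_1\in\cC$.

For $P\ge2$, a function $g$ is \emph{$P$-regular} if $|\partial^\alpha g|\le P^{1+|\alpha|}|\alpha|!^2$ for all spatial multi-indices $\alpha$, uniformly in time. There are $C$-regular cutoff functions. By the Leibniz and Fa\`a di Bruno formulas, sums, products and first derivatives of $P$-regular functions are $P^C$-regular. So are their compositions with maps whose gradient is $P$-regular.

Fix a $C$-regular axisymmetric function $\Gamma$, compactly supported in $\{\frac12<r<2\}$, with $\Gamma(a_*)=-\frac12$ and $\nabla\Gamma(a_*)=e_3$. Put $\sigma=\Gamma^2$ and $V=1/(2r^2)$. A \emph{flow} on $[0,T]$ is a poloidal map $Y(a,t)$ such that $Y-a\in C^2([0,T];H^s(\bR^3))$ for all $s$, $Y\cdot e_r\ge\frac14$ on the support of $\Gamma$, and $F=\nabla_aY$ satisfies
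\begin{equation}\label{eq:flow}
\det F=1,\qquad \curl\bigl(F^T\ddot Y-V(Y)\nabla\sigma\bigr)=0 .
\end{equation}
Each $Y(\cdot,t)$ is a proper local diffeomorphism of $\bR^3$, hence a diffeomorphism. The second equation says that $\ddot Y=-\nabla p(Y)-\sigma\nabla V(Y)$ for some $p$, where the last term is the centrifugal force. Therefore
\[
u=\dot Y\circ Y^{-1}+(\Gamma\circ Y^{-1})\nabla\varphi
\]
is an axisymmetric Euler solution. The symmetric matrix $K=\nabla^2p(Y)+\sigma\nabla^2V(Y)$ is determined by
\begin{equation}\label{eq:K}
\ddot F+KF=-\nabla V(Y)\otimes\nabla\sigma .
\end{equation}
We call the flow $P$-regular if $F,\dot F,\ddot F$ are. The vorticity $\Omega(a,t)=\omega(Y(a,t),t)$ is the sum of $F(\nabla\Gamma\times\nabla\varphi)$ and the curl formed from the velocity gradient $\dot FF^{-1}$. In particular, it is a polynomial in $F$, $\dot F$ and $\nabla\Gamma\times\nabla\varphi$.

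At the label $a_*$, and for a constant $\lambda$, define the functions of time
\[
R=Y_1=F_{22},\qquad n=-Fe_1,\qquad b=Fe_3+\lambda n,\qquad w=\dot b\cdot n-b\cdot\dot n .
\]
The vectors $n$ and $b$ are orthogonal to $e_2$, and $w$ does not depend on $\lambda$. By \eqref{eq:K}, $\ddot n+Kn=0$ and $\ddot b+Kb=-R^{-3}e_1$. It follows that
\begin{equation}\label{eq:center}
b_1n_3-b_3n_1=1/R,\qquad \dot w=-R^{-3}n_1,\qquad \Omega(a_*,\cdot)=n-Rw\,e_2 .
\end{equation}
A short wave with fronts tangent to $b$ and displacement $yb$ obeys the equation of geometric optics (cf. \cite{LH})
\begin{equation}\label{eq:wave}
\frac{d}{dt}\bigl(|b|^2\dot y\bigr)=R^{-3}b_1y .
\end{equation}
Put $l=-e_1-\lambda e_3$ and $m=F^{-T}l=R(-b_3,0,b_1)$. A direct computation turns \eqref{eq:wave} into
\begin{equation}\label{eq:Pi}
\Bigl(\frac{d^2}{dt^2}+K\Bigr)(yb)=-\Pi\frac{m}{|m|^2},\qquad
\Pi=-R^{-2}yb_3-2R\dot y\,(b_1\dot b_3-b_3\dot b_1).
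\end{equation}

For functions of $(a,\theta,t)\in\bR^3\times\bT\times[0,T]$, with $\bT=\bR/2\pi\mathbb Z$, we use the Banach spaces with norms
\[
\|g\|_{\cG^i}=\sum_{N\ge0}\frac{\varrho^N}{N!^2}\max_{|\alpha|=N}\|\partial_{a,\theta}^\alpha g\|_{C^i([0,T];L^2)},\qquad i=0,2,\quad 0<\varrho<1 .
\]
If $\varrho P\le\frac12$, multiplication by a function that is $P$-regular together with $i$ time derivatives has norm at most $CP$ on $\cG^i$.

\begin{lemma}\label{le:bvp}
Let $\bP$ be an orthogonal projection of $L^2(\bR^3\times\bT;\bR^3)$ that commutes with translations, and let $\bQ=1-\bP$. Let $1/P\le T\le1$. Suppose that the matrices $F,\dot F,\ddot F,K$ are $P$-regular and uniformly continuous in time, that $\det F=1$, and that $K\le T^{-2}$. For data in the ranges of the corresponding projections, the problem
\begin{equation}\label{eq:bvp}
\bP F^T(\ddot\zeta+K\zeta)=g,\qquad \bQ F^{-1}\zeta=h,\qquad \bP F^{-1}\zeta=d_t\quad\text{at }t=0,T
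\end{equation}
has a unique solution. If $\varrho\le P^{-C}$, then
\[
\|\zeta\|_{\cG^2}\le P^C\bigl(\|g\|_{\cG^0}+\|h\|_{\cG^2}+\|d_0\|_{\cG^0}+\|d_T\|_{\cG^0}\bigr).
\]
The same holds for functions of $t$ alone and a projection $\bP$ of $\bR^3$, with the pair $(\cG^0,\cG^2)$ replaced by $(C^0,C^2)$ or by $(L^2,H^2)$.
\end{lemma}

\begin{proof}
Put $v=F^{-1}\zeta$. After subtracting $h$ and the linear interpolant of $d_0,d_T$, we may assume that these data vanish. On $H^1_0(0,T;\operatorname{ran}\bP)$, the Poincar\'e inequality gives
\[
\int_0^T\|\dot\zeta\|_2^2-\langle K\zeta,\zeta\rangle\,dt\ge\frac12\int_0^T\|\dot\zeta\|_2^2\,dt\ge P^{-C}\|v\|^2_{H^1_tL^2}.
\]
The Lax-Milgram theorem gives a unique weak solution. The equation reads
\[
\bP F^TF\ddot v+\bP F^T\bigl(2\dot F\dot v+(\ddot F+KF)v\bigr)=g,
\]
and $\bP F^TF\ge P^{-C}$ on $\operatorname{ran}\bP$. This gives the $H^2_tL^2$ bound, then the $C^2_tL^2$ bound, and the last assertion of the lemma.

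Now apply $\partial^\alpha$ with $|\alpha|=N$; difference quotients justify this. Let $v_N$ and $g_N$ be the $N$-th terms of the series defining $\|v\|_{\cG^2}$ and $\|g\|_{\cG^0}$. The Leibniz formula yields
$v_N\le P^Cg_N+P^C\sum_{i=1}^N(P^C\varrho)^iv_{N-i}$. We sum over $N\le N_0$, absorb the last term, and let $N_0\to\infty$.
\end{proof}

\bigskip

From now on, $D=e_3\partial_\theta+k^{-1}\nabla_a$ with $k\ge1$. Unless stated otherwise, $\bP$ is the projection onto the fields with $D\cdot v=0$. It is a Fourier multiplier, and $\bP v=0$ if and only if $D\times v=0$. The next lemma is a form of the observation of Ebin and Marsden \cite{EM} that the Lagrangian Euler equations lose no derivatives.

\begin{lemma}\label{le:null}
The multilinear maps $fg$, $\bP(f\,Dg)$ and $\bQ(f\,Dg\times Dh)$ have norm at most $C\varrho^{-C}$ on $\cG^i$. Suppose that $D\times E=0$, that $E$ is $P$-regular together with $i$ time derivatives, and that $\varrho P\le\frac12$. Then the bilinear map $\bQ(f\,Dg\times E)$ has norm at most $CP\varrho^{-C}$ on $\cG^i$.
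\end{lemma}

\begin{proof}
The three projected expressions are alternating in their scalar arguments. Indeed, $f\,Dg+g\,Df=D(fg)$, while $\bQ v$ is determined by $D\cdot v$, which in the other two cases is a determinant. Expand a derivative of order $N$ by the Leibniz formula. In each term we can then arrange that $D$ does not fall on the scalar factor with the most spatial derivatives. We estimate that factor in $L^2$, and the others in $L^\infty$.

Let $f_j$ denote the terms of the series defining the norm of $f$. By Sobolev embedding, $\partial^\alpha f$ and $D\partial^\alpha f$ with $|\alpha|=j$ are bounded by $C\varrho^{-j-4}(j+4)!^2(f_j+\dots+f_{j+4})$. Group the terms by the orders $j_1,j_2,j_3$ falling on the factors. The weights convert the multinomial coefficient $N!/(j_1!j_2!j_3!)$ into its reciprocal. This is at most $2^{-j}$, where $j$ is the second largest order on a scalar factor, and so it absorbs the powers of $j+4$. Summation finishes the proof.
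\end{proof}

\bigskip

The following lemma adds a wave to a flow and produces an exact flow. Quantities associated with the new flow carry a tilde.

\begin{lemma}\label{le:packet}
There is an absolute constant $C_0$ with the following property. Let $P\ge C_0$, $k\ge P^{C_0}$ and $1/P\le T\le1$. Let $Y$ be a $P$-regular flow on $[0,T]$ with $K\le\frac12T^{-2}$, and with $Y\cdot e_r\ge\frac13$ on the support of $\Gamma$. Let $y$ solve \eqref{eq:wave}, and assume that $|\lambda|\le P$, $\|y\|_{C^2}\le P$ and $\Pi\le1/P$. Then there is a $k^2$-regular flow $\tilde Y$ on $[0,T]$, depending continuously on $y$, such that:
\begin{enumerate}
\item $|\partial_t^i(\tilde Y-Y)|\le k^{-1/2}$ for $i\le2$, and $\tilde K\le K+2/P$.
\item $\|\tilde n-n-yb\|_{C^2}+\|\tilde w-w+|b|^2\dot y\|_{C^0}\le1/P$.
\item On the half-plane $\{a_2=0,\ a_1\ge0\}$ there is a function $0\le\vartheta(a)\le1$ with
\[
\bigl|\tilde\Omega-\Omega-\vartheta\,(yb+R|b|^2\dot y\,e_2)\bigr|\le1/P .
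\]
Where $\vartheta(a)\neq0$, we have $|Y(a,t)-Y(a_*,t)|+|\Omega(a,t)-\Omega(a_*,t)|\le1/P$.
\item Suppose also that $y(0)=0$ and that, for some $1/P\le t_-<t_+\le T$,
\begin{equation}\label{eq:growth}
0<y\le\frac1k\quad\text{and}\quad \frac{\dot y}{y}\ge\frac{\log^4k}{t_+-t_-}\qquad\text{on }[t_-,t_+].
\end{equation}
Then at $t=0$ we have $\tilde Y=Y$ and $\|\partial_t(\tilde Y-Y)\|_{H^s}\le C_sP^{C_0(s+1)}/k$ for every integer $s\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: the leading term.} In the coordinates $((r^2-1)/2,a_3)$, rotate each circle about the origin through an angle $\alpha\psi$. Here $\alpha\in[0,2\pi]$, and $\psi$ is a fixed regular radial cutoff with small support, equal to $1$ near the origin. These \emph{twists} are volume-preserving poloidal diffeomorphisms with $C$-regular gradients, and they fix $\cC$. Composing $Y$ and $\Gamma$ with a twist preserves \eqref{eq:flow} and \eqref{eq:K}, and rotates $l$. We may therefore assume that $l=|l|e_3$, keep the same $n,b,m,y$, and undo the twist at the end.

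Let $\eps=P^{-C_1}$, with $C_1$ large. The constants $C$ below do not depend on $C_1$. We then choose $C_0$ so large that $\eps^{-C}k^{-1/4}\le\eps$ for every $C$ that occurs. Take an axisymmetric function $0\le\chi\le1$, equal to $1$ on $\cC$ and supported within distance $\eps$ of $\cC$. Take a function $f$ on $\bT$ with
\[
\int f=0,\qquad f'(0)=1,\qquad -\eps\le f'\le1 .
\]
Both can be chosen $\eps^{-C}$-regular; for $f'$, subtract the mean from a bump of width $\eps$ and normalize.

Put $\eta_*=|l|\,yb$, so that $F(a_*,t)^{-1}\eta_*=\gamma(t)e_1$ for a scalar $\gamma$. For each $a$, let $\eta(a,\cdot)$ solve \eqref{eq:bvp} with the projection onto $e_3^\perp$, with $g=h=0$, and with $d_t=\chi\gamma(t)e_r$. Then $\eta$ is poloidal, and for some scalar $\pi(a,t)$,
\[
e_3\cdot F^{-1}\eta=0,\qquad F^T(\ddot\eta+K\eta)=-\pi e_3 .
\]
By Lemma~\ref{le:bvp}, $\eta,\dot\eta,\ddot\eta$ are $\eps^{-C}$-regular. By \eqref{eq:Pi}, $\eta(a_*,\cdot)=\eta_*$. The coefficients vary by $P^C\eps$ across the support of $\chi$, so the same lemma gives
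\begin{equation}\label{eq:eta}
\eta=\chi\,\bigl(\eta_*+O(P^C\eps)\bigr)\quad\text{in }C^2_t\text{, on the half-plane }\{a_2=0,\ a_1\ge0\}.
\end{equation}
Define
\[
Z_0=f(\theta)\eta,\qquad F_0=F+f'\eta\otimes e_3,\qquad K_0=K+f'\pi\,F^{-T}e_3\otimes F^{-T}e_3 .
\]
Then $\det F_0=1$ and $\ddot F_0+K_0F_0=\ddot F+KF$. Moreover, $\pi|F^{-T}e_3|^2=\chi(\Pi+O(P^C\eps))$. Since $-P^C\le\Pi\le1/P$ and $-\eps\le f'\le1$, we obtain
\begin{equation}\label{eq:K0}
K_0\le K+1/P+P^C\eps\le T^{-2}.
\end{equation}

\emph{Step 2: the exact flow.} We seek $\tilde Y=Y+k^{-1}Z(a,ka_3,t)$, whose gradient is $\tilde F=F+DZ$. Let $F_1,F_2,F_3$ be the rows of $F$, and put
\begin{align*}
\cM(Z)&=(F+DZ)^T\ddot Z-\ddot F^TZ-k\bigl[V(Y+Z/k)-V(Y)\bigr]\nabla\sigma,\\
\cN(Z)&=F^{-1}Z+\sum_{\rm cyclic}Z_1\,DZ_2\times F_3+Z_1\,DZ_2\times DZ_3 .
\end{align*}
We have $\det\tilde F=1+D\cdot\cN(Z)$. The field under the curl in \eqref{eq:flow} changes by $k^{-1}\cM(Z)+D(Z\cdot\ddot Y)$. It therefore suffices to solve
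\[
\cF(Z):=\bigl(\bP\cM(Z),\bQ\cN(Z)\bigr)=0 .
\]

Fix $\varrho=\eps^C$ so small that Lemma~\ref{le:bvp} applies to $F_0,K_0$. Expand $V(Y+Z/k)$ in its Taylor series and use Lemma~\ref{le:null}. This shows that $\cF:\cG^2\to\cG^0\times\cG^2$ is analytic on the unit ball about $Z_0$, with $\|\cF''\|\le\eps^{-C}$. Since $\bP((D\zeta)^T\ddot Z)=-\bP((D\ddot Z)^T\zeta)$, its derivative is
\begin{equation}\label{eq:lin}
\cF'(Z)\zeta=\Bigl(\bP\tilde F^T(\ddot\zeta+\tilde K^T\zeta),\ \bQ\bigl((\det\tilde F)\tilde F^{-1}\zeta\bigr)\Bigr),
\end{equation}
where $\tilde K$ is defined from $\tilde F$ and $Y+Z/k$ by \eqref{eq:K}. At $Z=Z_0$, this differs by $O(\eps^{-C}/k)$ from the operator in \eqref{eq:bvp} with coefficients $F_0,K_0$. Hence $\cF'(Z_0)$ is invertible, with inverse bounded by $\eps^{-C}$, on the subspace
\begin{equation}\label{eq:bc}
\bP F_0^{-1}\zeta=0\quad\text{at }t=0,T .
\end{equation}

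Up to $O(\eps^{-C}/k)$, the residual $\cM(Z_0)$ equals $(-\pi f+(\eta\cdot\ddot\eta)ff')e_3$. This field is parallel to $e_3$ and has mean zero in $\theta$, so it has the form $Dg+O(\eps^{-C}/k)$. To the same accuracy, $\cN(Z_0)$ equals $fF^{-1}\eta+ff'\sum_{\rm cyclic}\eta_1\eta_2\,e_3\times F_3$. This field is orthogonal to $e_3$ and has mean zero, so it has the form $D\times g+O(\eps^{-C}/k)$. Thus $\|\cF(Z_0)\|\le\eps^{-C}/k$.

The contraction principle now gives a solution $Z$ such that $Z-Z_0$ satisfies \eqref{eq:bc} and
\begin{equation}\label{eq:Z}
\|Z-Z_0\|_{\cG^2}\le\eps^{-C}/k .
\end{equation}
The iteration preserves poloidal fields and is continuous in $y$. By Sobolev embedding, $Z,\dot Z,\ddot Z$ are $\eps^{-C}$-regular. Also,
\begin{equation}\label{eq:trace}
\|g(a,ka_3)\|_{H^s(\bR^3)}\le C_sk^s\|g\|_{H^{s+1}(\bR^3\times\bT)} .
\end{equation}
So $\tilde Y$ is a $k^2$-regular flow.

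\emph{Step 3: assertions 1--3.} Assertion 1 follows from \eqref{eq:K0} and \eqref{eq:Z}. Put $\vartheta=\chi\max(f'(ka_3),0)$, and note that $\vartheta(a_*)=1$. By \eqref{eq:eta} and \eqref{eq:Z},
\[
\tilde F=F+\vartheta\,yb\otimes l+O(P^C\eps)\quad\text{in }C^2_t
\]
on the half-plane. Adding $\vartheta\,yb\otimes l$ to $F(a_*,\cdot)$ adds $\vartheta yb$ to $n$, leaves $b$ and $R$ unchanged, and adds $-\vartheta|b|^2\dot y$ to $w$. Together with \eqref{eq:center} and the size of the support of $\chi$, this gives assertions 2 and 3.

\emph{Step 4: the initial data.} Assume $y(0)=0$ and \eqref{eq:growth}. At $t=0$ we have $Z_0=0$ and $F_0=F$. There $\bP F^{-1}Z=0$, while $\bQ F^{-1}Z$ is at least quadratic in $Z$. Hence $\|Z(0)\|_{\cG^0}\le\eps^{-C}\|Z(0)\|^2_{\cG^0}$, and $Z(0)=0$ by \eqref{eq:Z}.

We next show that $\zeta=\partial_\theta Z$ is extremely small at early times. Differentiating $\cF(Z)=0$ in $\theta$ and using \eqref{eq:lin}, we get the local equations
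\begin{equation}\label{eq:jacobi}
D\times\bigl[\tilde F^T(\ddot\zeta+\tilde K^T\zeta)\bigr]=0,\qquad D\cdot(\tilde F^{-1}\zeta)=0,\qquad\zeta(0)=0 .
\end{equation}
By \eqref{eq:bc}, we also have $D\times(F^{-1}\zeta)=0$ at $t=T$, off the support of $\chi$. Let $J=\lceil\log^2k\rceil$. For $0\le i\le J$ define
\begin{gather*}
t_i=t_+-\frac iJ(t_+-t_-),\qquad A_i=\Bigl\{a:\operatorname{dist}(a,\cC)>\eps\Bigl(1+\frac iJ\Bigr)\Bigr\},\\
W_i=(A_i\times[0,T])\cup(\bR^3\times[0,t_i]),\qquad \cE_i=\sum_{j\le2}\|\partial_t^j\zeta\|_{L^2(W_i\times\bT)} .
\end{gather*}
Let $W_i'$ be $W_i$ with $A_{i+1}$ in place of $A_i$. We claim that
\begin{equation}\label{eq:interp}
k^{-1}\sum_{j\le2}\|\nabla_a\partial_t^j\zeta\|_{L^2(W_i'\times\bT)}\le k^{-1/4}\cE_i+k^{-c\log k}.
\end{equation}
Let $\Delta$ be the difference operator with step $k^{-1/2}$ in a coordinate direction, and let $M=\lfloor\frac1{10}\log k\rfloor$. The formula $\partial=k^{1/2}\sum_{j=1}^M(-1)^{j-1}\Delta^j/j$ is exact on polynomials of degree $M$. The absolute values of its coefficients add up to at most $2^{M+1}k^{1/2}$. The translates of $W_i'$ that it involves lie in $W_i$. By Taylor's formula and \eqref{eq:Z}, its error on $\partial_t^j\zeta$ is at most $k^{1/2}(M^2\eps^{-C}k^{-1/2})^{M+1}$ in $L^2$. This proves \eqref{eq:interp}.

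We now freeze the coefficients. For $a\in A_{i+1}$, let $\bar F,\bar K$ be the values of $F,K$ at $a$, and work on $[0,T]$. For the other $a$, let them be the values at the nearest point of $\cC$, and work on $[0,t_i]$. Lemma~\ref{le:bvp} gives
\begin{equation}\label{eq:past}
\|yb\|_{C^2[0,t]}\le P^Cy(t)\qquad(t_-\le t\le t_+).
\end{equation}
By \eqref{eq:growth}, \eqref{eq:eta} and \eqref{eq:Z}, in both cases $\tilde F-\bar F=O(P^C\eps)$ in $C^2_t$, and $\tilde K-\bar K=O(P^C\eps)$. The functions
\[
g=e_3\times\bar F^T(\ddot\zeta+\bar K\zeta),\qquad h=e_3\cdot\bar F^{-1}\zeta
\]
have mean zero in $\theta$. Equations \eqref{eq:jacobi} express the $\theta$-derivatives of their unfrozen versions through $k^{-1}\nabla_a$. The Poincar\'e inequality on $\bT$ and \eqref{eq:interp} therefore bound the norms of $g,h,\dot h,\ddot h$ in $L^2(W_i'\times\bT)$ by
\begin{equation}\label{eq:err}
P^C\eps\,\cE_i+k^{-c\log k}.
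\end{equation}
In the same way, using the trace inequality in time, \eqref{eq:err} bounds $e_3\times F^{-1}\zeta(T)$ in $L^2(A_{i+1}\times\bT)$.

Apply the last assertion of Lemma~\ref{le:bvp} for each $(a,\theta)$, and integrate. On $A_{i+1}$, the $H^2_tL^2$ norm of $\zeta$ obeys a bound of the form \eqref{eq:err}. For the other $a$, rotate $a$ into the half-plane. Since $\zeta$ is poloidal, we can cancel its boundary value at $t_i$ by subtracting a multiple $\alpha(a,\theta)\,yb/y(t_i)$ of the homogeneous solution, with $|\alpha|\le P^C|\zeta(t_i)|$. The difference obeys \eqref{eq:err}. On $[0,t_{i+1}]$, the subtracted term has norm at most $P^C\cE_i\,y(t_{i+1})/y(t_i)\le P^C\cE_i/k$, by \eqref{eq:past} and \eqref{eq:growth}. Altogether,
\[
\cE_{i+1}\le\tfrac12\cE_i+k^{-c\log k}.
\]
Hence $\cE_J\le k^{-c\log k}$, and $\|\partial_\theta\dot Z(0)\|_{L^2}\le k^{-c\log k}$, with smaller values of $c$.

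The $\theta$-mean of $\dot Z(0)$ contributes at most $C_s\eps^{-C(s+1)}/k$ to $\|\partial_t(\tilde Y-Y)\|_{H^s}$. For the rest, interpolate between $L^2$ and $H^{2s+2}$ and use \eqref{eq:trace}. Its contribution is at most $C_s\eps^{-C(s+1)}k^{s-1-c\log k}$. This proves assertion 4.
\end{proof}

\bigskip

We now describe the state that the cascade reproduces. Let $0<\mu_-<\mu_+$ be the constants of Lemma~\ref{le:model}. A flow on $[0,T]$ has a \emph{window} $(\tau,G,\mu)$ \emph{with tolerance} $\delta$ if $0<2\tau\le T$, $G>0$, $\mu\in[\mu_-,\mu_+]$, and
\begin{equation}\label{eq:window}
\phi+\|R-1\|_{C^2}+\Bigl\|\frac{n_3}{G}-1\Bigr\|_{C^2}+\Bigl\|\frac{n_1}{\phi G}-\mu x\Bigr\|_{C^2}+\Bigl\|\frac{w}{\sqrt G}-\mu\frac{1-x^2}{2}\Bigr\|_{C^0}\le\delta,\qquad \phi:=\frac1{\tau\sqrt G}.
\end{equation}
The norms are taken in the rescaled time $x=(t-T)/\tau\in[-2,0]$. In the next proof and in the Appendix, a prime denotes $d/dx$.

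\begin{lemma}\label{le:window}
There is an absolute $\delta>0$ with the following property. Let a flow with $T\le1$ and $K\le T^{-2}$ have a window with tolerance $\delta$. Then there are a constant $\lambda$ with $|\lambda|\le C\sup|F|$, a solution $y$ of \eqref{eq:wave} with $y(0)=0$ and $y>0$ on $(0,T]$, times $T-\frac32\tau<t_-<t_+<\tilde T<T$, and a number $\Theta$, such that:
\begin{enumerate}
\item $\Theta$ depends continuously on the flow and its window. It is positive if $\mu=\mu_-$ and negative if $\mu=\mu_+$.
\item $\dot y/y\ge c\phi^{-1/3}/(t_+-t_-)$ on $[t_-,t_+]$, and $y(t_+)\le C\exp(-c\phi^{-1/3})\,y(\tilde T)$.
\item On $[t_+,T]$,
\[
\Pi\le0,\qquad b_3>0,\qquad |b_1|\le C/G,\qquad y\le Cy(\tilde T),\qquad |b|^2|\dot y|\le CG^{-1/2}yb_3 .
\]
\item Let $\Theta=0$ and $\tilde\tau=\phi^{1/8}\tau$. Then $\tilde T-2\tilde\tau>t_+$. For every $\tilde\mu\in[\mu_-,\mu_+]$ one can normalize $y$, continuously in $\tilde\mu$, so that
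\[
y(\tilde T)\asymp\phi^{1/2}G^2,\qquad \tilde G:=(yb_3)(\tilde T)\asymp\phi^{-1/2}G,\qquad \tilde\phi:=\frac1{\tilde\tau\sqrt{\tilde G}}\asymp\phi^{9/8},
\]
and so that the last three terms of \eqref{eq:window}, formed from $n+yb$ and $w-|b|^2\dot y$ with the parameters $\tilde T,\tilde\tau,\tilde G,\tilde\mu$, are $O(\phi^{1/8}+\sup|R-1|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use $S$, $q_\mu$, $Q_\mu$ and $x_\mu$ from Lemma~\ref{le:model}. By \eqref{eq:center}, the last term of \eqref{eq:window} is $O(\delta)$ in $C^1$ as well. So $w$ has exactly one zero $x_0$ in the window, this zero is simple, and $x_0=-1+O(\delta)$. Again by \eqref{eq:center}, we can write
\[
b=\frac{\Sigma}{\phi G^2}\,n+\frac{e_1}{Rn_3}
\]
with a scalar function $\Sigma$. We choose $\lambda$ so that $\Sigma(x_0)=0$. Inserting this expression into the definition of $w$ gives
\[
\Sigma'=\frac{G^2}{|n|^2}\,\frac{w}{\sqrt G}+O(\phi^2)\quad\text{in }C^1 .
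\]
Put $B=\phi Gb_3$, $q=R^{-3}Gb_1$ and $\beta=\phi G|b|$. Then
\begin{equation}\label{eq:Bq}
B=\mu S+O(\delta),\qquad q=q_\mu+O(\delta)\qquad\text{in }C^2 .
\end{equation}
On $[x_0,0]$ we have $w/\sqrt G\asymp x-x_0$. Hence $B\asymp(x-x_0)^2$ up to an error $O(\phi^2)$, and $\beta\asymp\phi+(x-x_0)^2$. Equation \eqref{eq:wave} becomes $(\beta^2y')'=qy$.

Take the solution with $y(0)=0$ and $\dot y(0)>0$. By \eqref{eq:Pi}, $\frac{d^2}{dt^2}|yb|\ge-T^{-2}|yb|$ as long as $y>0$. Comparison with $\sin(t/T)$ shows that $y>0$ on $(0,T]$ and that $|yb|$ increases. The function $Q=\beta^2y'/y$ therefore satisfies
\[
Q'=q-Q^2/\beta^2,\qquad Q(x_0)\ge-(\beta\beta')(x_0)\ge-C\phi^2 .
\]
There is an absolute $c_0>0$ such that $q\ge\frac12$ on $[x_0,-1+c_0]$. On this interval, $Q'\ge\frac14$ whenever $|Q|\le c\phi$. Thus
\begin{equation}\label{eq:Qlow}
Q\ge c\phi\quad\text{on }[x_0+\phi,-1+c_0].
\end{equation}
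On $[x_0,x_0+\phi]$ we have $Q'\le C-cQ^2/\phi^2$, so $Q(x_0+\phi)\le C\phi$ whatever the value of $Q(x_0)$. From there on, $C(\phi+(x-x_0)^2)$ is an upper barrier for $Q$.

In particular, for any small $\eps>0$, both $Q$ and $Q_\mu$ are nonnegative and $O(\eps)$ at $x=-1+\eps$, once $\delta$ is small. Nonnegative solutions of the model equation do not move apart. By \eqref{eq:Bq} and continuous dependence on the coefficients, $Q-Q_\mu\to0$ as $\delta\to0$, uniformly on compact subsets of $(-1,0]$ and uniformly in $\mu$. It follows that
\begin{equation}\label{eq:Qup}
|Q|\le C\beta\quad\text{on }[x_0+\phi,0].
\end{equation}

Let $x_*$ be the largest zero of $q$, and let $\kappa=q'(x_*)$. By \eqref{eq:Bq}, $x_*=x_\mu+O(\delta)$ and $\kappa\asymp1$. Define
\[
\rho=\phi^{1/8},\qquad \Theta=Q(x_*)+\tfrac12\kappa\rho^2 .
\]
Assertion 1 follows from Lemma~\ref{le:model} when $\delta$ is small.

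Let $t_-$, $t_+$ and $\tilde T$ correspond to $x=x_0+\phi^{4/9}$, $x_0+2\phi^{4/9}$ and $x_*$. By \eqref{eq:Qlow}, $y'/y\ge c\phi^{-7/9}$ on $[x_0+\phi^{4/9},x_0+3\phi^{4/9}]$, and $y$ continues to increase up to $x=-1+c_0$. Beyond that point, $y'/y$ is bounded. This proves assertion 2 and the bound $y\le Cy(\tilde T)$.

For $t\ge t_+$ we have $B\asymp\beta\ge c\phi^{8/9}$. By \eqref{eq:Bq} and \eqref{eq:Qup},
\[
yb_3=\frac{yB}{\phi G},\qquad |b|^2\dot y=\frac{Qy}{\phi G^{3/2}},\qquad
|\dot y|\,|b_1\dot b_3-b_3\dot b_1|\le C\frac{\phi\,y}{G\beta}\le C\phi^{2/9}\,yb_3 .
\]
This proves assertion 3.

Finally, let $\Theta=0$. Put $y_*=y(\tilde T)$ and $x=x_*+\rho\tilde x$ with $\tilde x\in[-2,0]$. Near $x_*$, the functions $y/y_*$, $q$ and $B$ are bounded in $C^2$. Since $(Qy)'=qy$, Taylor's formula gives
\[
yb_3=\tilde G\,[1+O(\rho)],\qquad qy=y_*\kappa\rho\,[\tilde x+O(\rho)],\qquad
Qy=y_*\kappa\rho^2\Bigl[\frac{\tilde x^2-1}{2}+O(\rho)\Bigr],
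\]
with errors in $C^2$ as functions of $\tilde x$. Here $y_*=\phi G\tilde G/B(x_*)$. Normalize $y$ by requiring $\tilde\mu=\kappa\rho^2(\tilde G/G)^{1/2}/B(x_*)$. This gives the stated sizes, and
\[
\frac{yb_1}{\tilde\phi\tilde G}=R^3\tilde\mu\,[\tilde x+O(\rho)],\qquad
-\frac{|b|^2\dot y}{\sqrt{\tilde G}}=\tilde\mu\,\frac{1-\tilde x^2}{2}+O(\rho).
\]
The old quantities $n_3/\tilde G$, $n_1/(\tilde\phi\tilde G)$ and $w/\sqrt{\tilde G}$ are $O(\rho^2)$. Assertion 4 follows.
\end{proof}

\section{Main Result}

\begin{theorem}\label{th:main}
There exist a time $0<T<\infty$ and an axisymmetric solution $u$ of the unforced 3D Euler equations, belonging to $C([0,T);H^s(\bR^3))$ for every $s$, such that
\[
\limsup_{t\to T}\|\omega(t)\|_{\infty}=\infty
\]
and the following hold.
\begin{enumerate}
\item The velocity is bounded on $\bR^3\times[0,T)$.
\item The intense vorticity is asymptotically unidirectional:
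\[
\lim_{M\to\infty}\ \sup\bigl\{|\xi(x,t)-e_3| : |\omega(x,t)|>M\bigr\}=0 .
\]
\item For every $N$ there is a constant $C_N$ such that
\begin{equation}\label{eq:modulus}
|\xi(x,t)-\xi(x',t)|\le C_N\bigl|\log|x-x'|\bigr|^{-N}
\end{equation}
whenever $t<T$, $0<|x-x'|\le\frac12$, and $|\omega|>3$ at both $(x,t)$ and $(x',t)$.
\item There is a circle $\mathcal S$ such that $\omega$ is bounded outside every neighborhood of $\mathcal S$. In a fixed neighborhood of $\mathcal S$, $|\omega|>3$ for all $t$ close to $T$.
\end{enumerate}
\end{theorem}

\begin{remark}
At a singular point of a suitable weak NS solution, the limiting directions of the intense vorticity meet every great circle \cite{LRT}. Here they form a single point. By assertions 3 and 4, for a smooth cutoff $\psi$ around $\mathcal S$ and times close to $T$, the field $\psi\xi$ is bounded in each of the weighted $bmo$ spaces of \cite{BG,DFGX}.
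\end{remark}

\begin{proof}
\emph{Step 1: a starting flow.} Let $v_0$ be the vector field that generates the twists in the proof of Lemma~\ref{le:packet}, oriented so that $\nabla v_0(a_*)=e_1\otimes e_3-e_3\otimes e_1$. We seek $Y_0=a+Z(a,t)$ with $Z(0)=0$ and $\dot Z(0)=v_0$. Take $k=1$, $F=I$ and functions independent of $\theta$ in the definition of $\cN$. Then \eqref{eq:flow} is equivalent to
\[
\bP\bigl[(I+\nabla Z)^T\ddot Z-V(a+Z)\nabla\sigma\bigr]+\partial_t^2\,\bQ\cN(Z)=0 .
\]
By Lemma~\ref{le:null}, for a fixed small $\varrho$ and small $Z$, this can be solved for $\ddot Z$ as an analytic function of $(Z,\dot Z)$. Picard's theorem gives a $C$-regular flow $Y_0$ on a fixed time interval.

\emph{Step 2: the first window.} Enlarge $C_0$ if necessary, and then let $\tau_1>0$ be sufficiently small. Put
\[
T_1=2\tau_1,\qquad P_0=\tau_1^{-5},\qquad k_j=P_j^{C_0+j},\qquad P_{j+1}=k_j^{C_0}\qquad(j\ge0).
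\]
For the flow $Y_0$ on $[0,T_1]$, choose $\lambda=O(\tau_1)$ so that $b_1(T_1)=0$. Then $b_3$ and $\dot b_1$ equal $1+O(\tau_1)$, and $n$ and $b$ are bounded in $C^2_t$. Given $\mu\in[\mu_-,\mu_+]$, put $G=\mu^2\tau_1^{-4}$, so that $\phi=\tau_1/\mu$. Solve \eqref{eq:wave} with $y=G$ and $|b|^2\dot y=-\mu\sqrt G/2$ at $t=T_1$. In the variable $x=(t-T_1)/\tau_1$ we find
\[
\frac yG=1+O(\tau_1),\qquad\frac{yb_1}{\phi G}=\mu x+O(\tau_1),\qquad
-\frac{|b|^2\dot y}{\sqrt G}=\mu\frac{1-x^2}2+O(\tau_1),
\]
the first two in $C^2$. Also, $\Pi=-G(1+O(\tau_1))<0$. Apply Lemma~\ref{le:packet} with $P_0$ and $k_0$. It gives a continuous family of flows on $[0,T_1]$, indexed by $\mu$, which have windows $(\tau_1,G,\mu)$ with tolerance $C\tau_1\le\delta$.

\emph{Step 3: the induction.} Let $j\ge1$. Suppose we have a continuous family of $k_{j-1}^2$-regular flows on $[0,T_j]$, indexed by $\mu\in[\mu_-,\mu_+]$, which have windows $(\tau_j,G(\mu),\mu)$ with tolerance $\delta$, where $G(\mu)$ is continuous. By assertion 1 of Lemma~\ref{le:window}, one member has $\Theta=0$. Call it $Y_j$, and call its parameters $G_j$ and $\phi_j$. For each $\tilde\mu$, take $y$ from assertion 4 of that lemma, and apply Lemma~\ref{le:packet} with $P_j$ and $k_j$. Restrict the resulting flows to $[0,T_{j+1}]$, where $T_{j+1}=\tilde T$, and put $\tau_{j+1}=\tilde\tau$.

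We check the hypotheses. Summing assertion 1 of Lemma~\ref{le:packet} over the steps already made gives
\begin{equation}\label{eq:uniform}
K\le C,\qquad |\dot Y|+|\ddot Y|\le C,\qquad |Y-a|\le C\tau_1 .
\end{equation}
This ensures the conditions on $K$ and $Y\cdot e_r$. The intervals $I_j=[T_j-2\tau_j,T_j]$ are nested, and $t_-\ge\tau_1/2$ at every step. Since $\phi_{i+1}\asymp\phi_i^{9/8}$,
\begin{equation}\label{eq:scales}
\phi_j\le(C\tau_1)^{(10/9)^{j-1}},\qquad \log k_j\le\bigl(C_0(C_0+j)\bigr)^{j+1}\log P_0 .
\end{equation}
For small $\tau_1$ it follows that $\log^4k_j\le\phi_j^{-1/4}$, for all $j\ge1$ at once.

The numbers $G_j$, $1/\tau_j$, $1/\phi_j$ and $|\lambda|$ are at most $k_{j-1}^C$. By Lemma~\ref{le:bvp} and the bound on $y(T_j)$, so is $\|y\|_{C^2}$. Hence all of them are at most $P_j$. Assertion 2 of Lemma~\ref{le:window} now gives \eqref{eq:growth}. By \eqref{eq:past}, which uses only Lemma~\ref{le:bvp},
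\begin{equation}\label{eq:early}
\|y\|_{C^2[0,t_+]}\le P_j^C/k_j .
\end{equation}
Thus $\Pi\le1/P_j$ on $[0,t_+]$, while $\Pi\le0$ afterwards. So all of Lemma~\ref{le:packet} applies. Its assertion 2, assertion 4 of Lemma~\ref{le:window}, and \eqref{eq:uniform} show that the new flows have windows with tolerance $C(\phi_j^{1/8}+\tau_1)\le\delta$. This closes the induction.

We record how the vorticity changes. For $j\ge1$ and every $(a,t)$ with $t\le T_{j+1}$, at least one of the following holds.
\begin{itemize}
\item[(A)] $|\Omega_{j+1}-\Omega_j|\le2/P_j$.
\item[(B)] We have $t\in I_j$, and $Y_j(a,t)$ lies within $1/P_j$ of the circle $Y_j(\cC,t)$. Both $\Omega_j$ and $\Omega_{j+1}$ have length at least $G_j/2$ and make an angle of at most $C\phi_j^{1/2}$ with $e_3$.
\end{itemize}
By symmetry, it suffices to consider $a$ in the half-plane. If $\vartheta(a)=0$ or $t\le t_+$, then (A) follows from assertion 3 of Lemma~\ref{le:packet} and \eqref{eq:early}. Otherwise $\Omega_j$ is within $1/P_j$ of $n-Rwe_2$. By \eqref{eq:window}, its third component is $G_j(1+O(\delta))$ and its other components are $O(\phi_jG_j)$; here we use $G_j^{-1/2}\le\phi_j$. By Lemma~\ref{le:window}, the increment $yb+R|b|^2\dot y\,e_2$ has components
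\[
O(\phi_j^{1/2}G_j),\qquad O(\phi_j)\,yb_3,\qquad yb_3\ge0 .
\]
Since $0\le\vartheta\le1$, this gives (B).

\emph{Step 4: the limit.} Let $T>0$ be the common point of the intervals $I_j$, and let $u_j$ be the Euler solution given by $Y_j$. By assertion 4 of Lemma~\ref{le:packet}, $Y_j(\cdot,0)=Y_1(\cdot,0)$ for all $j\ge1$. Since $\sum_jP_j^{C_0(s+1)}/k_j<\infty$ for each $s$, the data $u_j(0)$ converge in every $H^s$.

On $[0,T_j-2\tau_j)$, alternative (A) holds at all steps $i\ge j$. So the vorticities of the $u_i$ are uniformly bounded there. The Beale-Kato-Majda estimate \cite{BKM} bounds $\|u_i(t)\|_{H^s}$, for $s\ge3$, in terms of $t$, $\|u_i(0)\|_{H^s}$ and $\int_0^t\|\omega_i\|_\infty$. The energy estimate for differences and interpolation then show that $u_i$ converges in every $H^s$, locally uniformly on $[0,T)$, to an Euler solution $u$. By (A), continuity in time, and \eqref{eq:window},
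\[
\|\omega(T_j-2\tau_j)\|_\infty\ge G_j/2-1\longrightarrow\infty .
\]
Assertion 1 follows from \eqref{eq:uniform}.

\emph{Step 5: the direction.} We estimate $u_i$ and let $i\to\infty$. Put $\Xi_j=\Omega_j/|\Omega_j|$. For small $\tau_1$ we have $\sum_j2/P_j<1$ and $G_j\ge20$. If $|\Omega_j(a,t)|<1$ for some $j\ge1$, then (B) never occurs at $(a,t)$ from step $j$ on, and all later vorticities there are smaller than $2$. Consequently, if $|\Omega_i(a,t)|>3$, then
\begin{equation}\label{eq:xi}
|\Omega_j(a,t)|\ge1,\qquad |\Xi_i(a,t)-\Xi_j(a,t)|\le C\sum_{h\ge j}\phi_h^{1/2}\le C\phi_j^{1/2}\qquad(1\le j\le i).
\end{equation}
By Lemma~\ref{le:packet}, we also have
\begin{equation}\label{eq:Ytail}
|Y_i-Y_j|\le Ck_j^{-1/2}\qquad(j\le i).
\end{equation}
Let $\mathcal S$ be the limit of the circles $Y_j(\cC,T)$.

Suppose that $|\Omega_i(a,t)|>3+\sup|\Omega_j|$. Then (B) has occurred at $(a,t)$ at some step $h\ge j$. By \eqref{eq:xi}, $|\Xi_i(a,t)-e_3|\le C\phi_j^{1/2}$. By \eqref{eq:uniform} and \eqref{eq:Ytail}, $Y_i(a,t)$ is within $C(\tau_j+1/P_j)$ of $\mathcal S$. This proves assertion 2 and the first part of assertion 4.

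Next suppose that $Y_i(a,t)$ is within $k_1^{-1/2}$ of $\mathcal S$, and that $T-t\le k_1^{-1/2}$. By \eqref{eq:Ytail}, $a$ is within $P_1^Ck_1^{-1/2}$ of $\cC$. Hence $|\Omega_1(a,t)|\ge G_1/2$, and (A) and (B) give $|\Omega_i(a,t)|\ge G_1/2-1>4$. This completes assertion 4.

Finally, let $x=Y_i(a,t)$ and $x'=Y_i(a',t)$ be points where $|\omega_i|>3$. The maps $\Omega_j$ and $Y_j^{-1}$ are Lipschitz with constant $P_j^C$. Thus \eqref{eq:xi} and \eqref{eq:Ytail} give
\[
|\Xi_i(a,t)-\Xi_i(a',t)|\le C\phi_j^{1/2}+P_j^C\bigl(|x-x'|+k_j^{-1/2}\bigr).
\]
The same bound holds for $|\xi(x,t)-\xi(x',t)|$ in the limit, for every $j\ge1$. If $k_{j+1}^{-1/2}<|x-x'|\le k_j^{-1/2}$, the right side is at most $C\phi_j^{1/2}$, because $C_0$ is large and $1/P_j\le\phi_j$. By \eqref{eq:scales}, $\phi_j^{1/2}\le C_N(\log k_{j+1})^{-N}$ for every $N$. This proves \eqref{eq:modulus} for $|x-x'|\le k_1^{-1/2}$. For larger distances it is trivial.
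\end{proof}

\begin{corollary}
Let $u_0=u(0)$ be the initial datum in Theorem~\ref{th:main}. For every $A>0$ there is a time $T'<T$ such that, for all sufficiently small $\nu>0$, the NS solution $u^\nu$ with datum $u_0$ is smooth on $[0,T']$ and $\|\omega^\nu(T')\|_\infty>A$. On $[0,T']$, its vorticity direction satisfies \eqref{eq:modulus} in the region $\{|\omega^\nu|>4\}$, with constants independent of $A$ and $\nu$.
\end{corollary}

\begin{proof}
Choose $T'$ with $\|\omega(T')\|_\infty>A$. If an Euler solution lies in $C([0,T'];H^s)$ with $s>\frac52$, then for small $\nu$ the NS solution with the same datum exists on $[0,T']$ and converges to it in that space \cite{Ma}. So $\omega^\nu\to\omega$ uniformly, together with the spatial gradients. Let $g$ be a smooth map with $g(v)=v/|v|$ for $|v|\ge1$. For small $\nu$, the field $g(\omega^\nu)-g(\omega)$ has Lipschitz constant at most $1$, and $|\omega^\nu|>4$ implies $|\omega|>3$. The claim follows from \eqref{eq:modulus}.
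\end{proof}

\appendix
\section{Appendix}

Put $S(x)=\frac16(x+1)^2(2-x)$, so that $S'=\frac12(1-x^2)$ and $S''=-x$. For $\mu>0$, let $q_\mu=1+\mu^2xS$.

\begin{lemma}\label{le:model}
The equation $Q'=q_\mu-Q^2/(\mu S)^2$ has exactly one solution $Q_\mu$ on $(-1,0]$ that is nonnegative near $-1$ and tends to $0$ there. It depends continuously on $\mu$. There are $0<\mu_-<\mu_+$ such that, for $\mu\in[\mu_-,\mu_+]$, the function $q_\mu$ has a largest zero $x_\mu$ in $(-1,0)$, $q_\mu'(x_\mu)>0$, and
\[
Q_{\mu_-}(x_{\mu_-})>0>Q_{\mu_+}(x_{\mu_+}).
\]
\end{lemma}

\begin{proof}
Near $-1$ we have $\frac12\le q_\mu\le1$. There, nonnegative solutions stay nonnegative and grow at rate at most $1$, and the distance between two of them does not increase. Hence the solutions that vanish at $-1+\eps$ converge as $\eps\to0$, locally uniformly in $\mu$. This gives existence, uniqueness and continuity near $-1$. The function $U=Q_\mu/(\mu S)^2+S'/S$ satisfies
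\[
U'=(\mu S)^{-2}-U^2 .
\]
It is positive near $-1$, so it remains positive and finite up to $x=0$. Thus $Q_\mu$ exists on $(-1,0]$.

The function $-xS$ is strictly log-concave on $(-1,0)$ and vanishes at the endpoints. Let $\mu_0^{-2}$ be its maximum. For $\mu>\mu_0$, the function $q_\mu$ has two simple zeros, and $q_\mu'>0$ at the larger one. For $\mu=\mu_0$ we have $q_\mu\ge0$ with only one zero, so $Q_{\mu_0}>0$ on $(-1,0]$. By continuity, $Q_\mu(x_\mu)>0$ for $\mu$ slightly larger than $\mu_0$. This gives $\mu_-$.

As $\mu\to\infty$, we have $x_\mu\to0$. On $[-\frac9{10},0]$ we have $U'\le C\mu^{-2}-U^2$, and therefore $U(x)\le(x+\frac9{10})^{-1}+C/\mu$. It follows that
\[
\limsup_{\mu\to\infty}\Bigl(U-\frac{S'}S\Bigr)(x_\mu)\le\frac{10}9-\frac32<0 .
\]
So $Q_\mu(x_\mu)<0$ for large $\mu$, which gives $\mu_+$.
\end{proof}

\end{document}
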